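\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\val{val}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Res{Res}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Xfrak}{\mathfrak{X}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\qfrak}{\mathfrak{q}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dbl}{[\![}
\newcommand{\dbr}{]\!]}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
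\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title[An Ax--Lindemann theorem for Sen weights]{An Ax--Lindemann theorem for Hodge--Tate--Sen weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge--Tate--Sen weights define an analytic map from the deformation space of a $d$-dimensional mod $p$ representation of a $p$-adic Galois group to an affine space. We assume that $p\nmid 2d$ and that the deformation problem is unobstructed. For fixed determinant, we prove that this map is surjective and that each irreducible component of each fiber is Zariski-dense in the spectrum of the deformation ring. We also show that the potentially semi-stable deformation spaces of regular weight have the largest possible dimension among the algebraic subvarieties of a fiber. The proof uses patched modules, a dimension bound for Iwasawa modules, and the density of the functions with a given infinitesimal character among the continuous functions on a compact $p$-adic group.
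\end{abstract}
\maketitle

\section{Introduction}

The lifts of a mod $p$ representation of a $p$-adic Galois group are the points of a scheme $\Spec R[1/p]$, and also of a rigid analytic space $\Xfrak$. Kisin \cite{Kisin} showed that the potentially semi-stable lifts of given weight and type form a closed subscheme. The generalized Hodge--Tate weights are, by the work of Sen \cite{Sen}, the roots of polynomials whose coefficients are unbounded analytic functions on $\Xfrak$. Their level sets can be far from algebraic. Hellmann and Schraen \cite{HS} proved, under hypotheses on the residual representation, that the crystabelline lifts of one regular integral weight are already dense in $\Spec R[1/p]$. Emerton and Pa\v{s}k\=unas \cite{EP} and B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP} extended this to other types and to all residual representations when $p\nmid 2d$.

In this paper we treat the weight map as a period map, and ask which algebraic subvarieties can be cut out by conditions on the weights. For Shimura varieties the analogous question is answered by the Ax--Lindemann theorem \cite{KUY}, and for local Shimura varieties by the work of Howe and Klevdal \cite{HK}. The density results above do not decide it. They concern regular integral weights only, and they say nothing about a single irreducible component of a level set. For characters, where the weight map is a logarithm, every level set is dense and yet each of its components is algebraic. We show that the determinant is the only source of such components.

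To state the results, let $K$ be an extension of $\Q_p$ of degree $n$ with absolute Galois group $\Gcal_K$. Let $\bar\rho:\Gcal_K\to\GL_d(\Fbb)$ be a continuous representation over a finite field of characteristic $p$, and assume that
\begin{equation}\label{hyp}
p\nmid 2d\qquad\text{and}\qquad \Hom_{\Gcal_K}(\bar\rho,\bar\rho(1))=0 .
\end{equation}
The framed deformation ring $R$ is then a power series ring in $m=d^2(n+1)$ variables, and its rigid generic fiber $\Xfrak$ is an open polydisc. Let $\Wcal$ be the affine space of tuples $(P_\sigma)$ of monic polynomials of degree $d$, indexed by the embeddings $\sigma:K\hookrightarrow\bar\Q_p$. The Sen polynomials define a morphism $\omega:\Xfrak\to\Wcal$.

Fix a lift $\psi$ of $\det\bar\rho$. We write $R^\psi$ and $\Xfrak^\psi$ for the deformation ring and space with determinant $\psi$. We write $\Wcal^\psi\subset\Wcal$ for the subspace on which the sum of the roots of each $P_\sigma$ is the $\sigma$-weight of $\psi$.

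\begin{theo}\label{main}
Assume \eqref{hyp}. The map $\omega:\Xfrak^\psi\to\Wcal^\psi$ is surjective, and every irreducible component of every fiber is Zariski-dense in $\Spec R^\psi[1/p]$.
\end{theo}

The weights need not be integral or regular. If $Z\subset\Wcal^\psi$ is a closed analytic subspace, each irreducible component of $\omega^{-1}(Z)$ contains a non-empty open subset of a fiber, and is therefore dense as well. So no proper algebraic subvariety is a component of a locus defined by the weights. Our second result concerns the algebraic subvarieties lying inside a fiber. Put
\[\nu=n\,d(d-1)/2 .\]

\begin{theo}\label{maximal}
Assume \eqref{hyp}. A closed subscheme of $\Spec R[1/p]$ on whose closed points $\omega$ is constant has dimension at most $d^2+\nu$.
\end{theo}

The potentially semi-stable deformation spaces of regular weight are equidimensional of dimension $d^2+\nu$ by \cite[Theorem 3.3.4]{Kisin}. Hence their components are maximal irreducible algebraic subvarieties of the fibers of $\omega$.

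The same method gives a density statement in the rigid space. For the trivial type this is the density of crystalline points, proved with the infinite fern by Colmez, Kisin, Chenevier and Nakamura, and in general in \cite{BIP}, to which we refer for the history. Here the type may be, for example, supercuspidal.

\begin{theo}\label{types}
Assume \eqref{hyp} and let $\tau$ be an inertial type. The potentially crystalline lifts of type $\tau$ and regular weight are dense in $\Xfrak$ for the analytic Zariski topology.
\end{theo}

We use the patched module $M$ of \cite{CEGGPS}, which is free over an Iwasawa algebra. As in \cite{HS} and \cite{EP}, an element of $R$ then becomes a matrix of measures, and can be tested on any dense family of functions. We take the analytic functions with a prescribed infinitesimal character. Their density is a form of the faithfulness of Verma modules, due to Ardakov and Wadsley \cite{AW}. The link between infinitesimal characters and Sen weights is due to Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS1}. We can isolate a single component of a fiber because the corresponding quotient of a completed enveloping algebra is a domain.

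To reach all components we need to know that no fiber of $M$ in characteristic zero vanishes. We deduce this in section \ref{patched} from a dimension bound for families of Iwasawa modules with an infinitesimal character, Theorem \ref{bound}. For a single representation of $\GL_2(\Q_p)$ the bound is due to Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS2}, and for $\GL_2(K)$ to Sorgdrager \cite{Sor}. We follow their method of taking symbols of central elements. We give a complete proof because we need families and all $d$, and we claim no priority for the case of a single representation.

Both conditions in \eqref{hyp} are used, the first for patching and for twisting, the second in Proposition \ref{fibers}. We do not treat obstructed $\bar\rho$, and we do not classify all maximal algebraic subvarieties of the fibers.

\bigskip
{\bf Notations:} The coefficient field $L$ is a finite extension of $\Q_p$ containing all conjugates of $K$, with ring of integers $\Ocal$, uniformizer $\varpi$ and residue field $\Fbb$. We enlarge it when convenient, and normalize $\val(p)=1$. We put $G_0=1+p^2M_d(\Ocal_K)$ and
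\[\gfrak=\mathfrak{gl}_d(K)\otimes_{\Q_p}L=\prod\nolimits_\sigma\mathfrak{gl}_d(L),\qquad \gfrak'=\prod\nolimits_\sigma\mathfrak{sl}_d(L).\]
The centers of their enveloping algebras are $Z(\gfrak)$ and $Z(\gfrak')$. We write $c_i$ for the coefficient of the characteristic polynomial that is homogeneous of degree $i$.

For a compact $p$-adic Lie group $H$ let $D(H)$ be its algebra of $L$-valued locally $\Q_p$-analytic distributions. It is faithfully flat over $\Ocal\dbl H\dbr[1/p]$ by \cite[Theorem 5.2]{ST}. For a finitely generated $\Ocal\dbl H\dbr$-module $N$ we put $N^\an=D(H)\otimes_{\Ocal\dbl H\dbr}N$. Suppose that $H$ is uniform with ordered basis $g_i$, and let $b_i=g_i-1$. Then $\Ocal\dbl H\dbr$ consists of the series in ordered monomials $b^I$ with coefficients in $\Ocal$, and $D(H)$ of the series over $L$ that converge on the open unit polydisc \cite[\S4]{ST}. On $\Xfrak$ we use Kiehl's theorems A and B \cite{Kiehl} without further comment.

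\section{Modules with an infinitesimal character}

In this section $p$ is any prime. Let $A=\Ocal\dbl\Z_p^s\dbr$ be a power series ring with maximal ideal $\mfrak_A$. Put $H=G_0\times\Z_p^s$ and $\Lambda=\Ocal\dbl H\dbr=A\dbl G_0\dbr$.

\subsection{Dimension}
The ring $\Lambda$ is local and noetherian. The graded ring for its maximal ideal $\mfrak$ is a commutative polynomial ring over $\Fbb$ in $1+\dim H$ variables. For a finitely generated $\Lambda$-module $N$ let $\dim N$ be the degree of the polynomial that gives the length of $N/\mfrak^kN$ for large $k$. This number is unchanged if the filtration is replaced by a linearly equivalent one. In particular it does not change when we add or remove central variables, as long as $N$ stays finitely generated. We use the following facts; see \cite{Bjork}, \cite{Venjakob} and \cite[Appendix A]{GN}.
\begin{enumerate}
\item[(D1)] We have $\Ext^i_\Lambda(N,\Lambda)=0$ for $i<\dim\Lambda-\dim N$.
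\item[(D2)] In a short exact sequence the dimension of the middle term is the maximum of the other two. If $t$ is an injective endomorphism of $N\neq0$, then $\dim N/tN<\dim N$.
\item[(D3)] For $t\in\mfrak_A$ we have $\dim N/tN\geq\dim N-1$. If $A$ acts on $N$ through a quotient $\bar A$, then $\dim N\leq\dim\bar A+\dim N/\mfrak_AN$.
\end{enumerate}
The first part of (D3) holds because $N/\mfrak^kN$ is filtered by $k$ quotients of $N/(t,\mfrak^k)N$. The second part follows by applying the first to a system of parameters of $\bar A$.

\subsection{Nilpotent pencils}
Let $k$ be an algebraically closed field of characteristic $p$. For a power $q$ of $p$ and a matrix $Y$, let $Y^{(q)}$ be the matrix of $q$-th powers of the entries. We call $(X,Y)$ a \emph{nilpotent pencil} if $X+tY$ is nilpotent for an indeterminate $t$. The following argument is a version of Laumon's proof that the global nilpotent cone is isotropic \cite{Laumon}; compare also \cite{CM}.

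\begin{lem}\label{form}
Let $F$ be a field containing $k$. For a nilpotent $X\in M_d(F)$ choose $g\in\GL_d(F)$ such that $g^{-1}Xg$ is strictly upper triangular. Then
\[\lambda(X)=\tr(X\,dg\,g^{-1})\in\Omega^1_{F/k}\]
does not depend on $g$. If $(X,Y)$ is a nilpotent pencil, then $\lambda(X+Y)=\lambda(X)+\lambda(Y)$.
\end{lem}

\begin{proof}
Replacing $g$ by $gb$ with $b$ upper triangular adds $\tr(g^{-1}Xg\cdot db\,b^{-1})=0$. Multiplying $g$ on the right by a permutation matrix does not change $dg\,g^{-1}$. The first claim now follows from the Bruhat decomposition.

The same argument defines $\lambda(X+tY)\in\Omega^1_{F/k}\otimes_FF(t)$, where $t$ is treated as a constant. As $F[t]$ is a principal ideal domain, we may take $g\in\GL_d(F[t])$. So $\lambda(X+tY)$ is a polynomial in $t$, with values $\lambda(X)$ at $0$ and $\lambda(X+Y)$ at $1$. Likewise $t^{-1}\lambda(X+tY)=\lambda(t^{-1}X+Y)$ is a polynomial in $t^{-1}$ with constant term $\lambda(Y)$. Hence $\lambda(X+tY)=\lambda(X)+t\lambda(Y)$.
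\end{proof}

\begin{prop}\label{pencils}
Let $q>1$ be a power of $p$. Let $\mathcal C$ be the variety of $(Y_1,\dots,Y_n)\in M_d(k)^n$ such that $(Y_i,Y_{i+1})$ is a nilpotent pencil for $1\leq i\leq n$, where $Y_{n+1}=Y_1^{(q)}$. Then $\dim\mathcal C\leq\nu$.
\end{prop}

\begin{proof}
Let $F$ be the function field of an irreducible component and $(Y_i)$ its generic point. For a nilpotent $X\in M_d(F)$ put $E_X=[M_d(F),X]$ and $o(X)=\dim E_X\leq d(d-1)$. The formula
\[\langle[u,X],[v,X]\rangle=\tr(X[u,v])\]
defines a non-degenerate alternating form on $E_X$. Write $X=gJg^{-1}$ with $J$ in Jordan form. For a $k$-derivation $\delta$ of $F$ we get $\delta X=[\delta g\,g^{-1},X]\in E_X$. Differentiating $\lambda(X)=\tr(Jg^{-1}dg)$ gives
\begin{equation}\label{dlambda}
d\lambda(X)(\delta,\delta')=-\langle\delta X,\delta'X\rangle .
\end{equation}

Fix $i$, and put $X=Y_i$, $Y=Y_{i+1}$ and $Z=-X-Y$. In the orthogonal sum $E_X\oplus E_Y\oplus E_Z$ consider the subspaces
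\[E'=\{(\delta X,\delta Y,\delta Z)\},\qquad E''=\{([u,X],[u,Y],[u,Z])\}.\]
The first is isotropic by Lemma \ref{form} and \eqref{dlambda}. The second is orthogonal to every triple with sum zero. So $E'+E''$ is isotropic. It surjects onto $E_Y$, and the kernel contains the triples $(\delta X,0,-\delta X)$ with $\delta Y=0$. It follows that
\[\dim\{\delta Y_i\mid\delta Y_{i+1}=0\}\leq\tfrac12\big(o(Y_i)-o(Y_{i+1})+d(d-1)\big).\]

Now let $\mathcal D_i$ be the space of $k$-derivations of $F$ that kill $Y_i,\dots,Y_{n+1}$. Then $\mathcal D_1=0$. Every derivation kills $q$-th powers, so $\mathcal D_{n+1}$ is the space of all derivations, and its dimension is that of the component. The last inequality bounds $\dim\mathcal D_{i+1}/\mathcal D_i$. Summing over $i$ and using $o(Y_{n+1})=o(Y_1)$ gives the claim.
\end{proof}

\subsection{Filtrations of the Iwasawa algebra}
Let $K_0$ be the maximal unramified subfield of $K$ and write $n=ef$ with $f=[K_0:\Q_p]$. Choose a uniformizer $\varpi_K$ of $K$ and a $\Z_p$-basis $\mathcal B$ of $\Ocal_{K_0}$. As an ordered basis $(g_i)$ of $H$ we take the elements
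\[\exp(p^2\varpi_K^{\,j}\alpha E_{ab}),\qquad 0\leq j<e,\quad\alpha\in\mathcal B,\quad 1\leq a,b\leq d,\]
followed by the standard basis of $\Z_p^s$. We give $b_i=g_i-1$ the weight $w_i=p^{j/e}$ in the first case and $w_i=1$ in the second. For a real number $W\geq p^2$ put
\[v_W\Big(\sum\nolimits_I a_Ib^I\Big)=\min\nolimits_I\Big(W\val(a_I)+\sum\nolimits_iI_iw_i\Big).\]
The induced filtration $v$ of $\Lambda/\varpi$ does not depend on $W$.

\begin{lem}\label{filtration}
The function $v_W$ is a ring filtration of $\Lambda$. Its graded ring is the commutative polynomial ring $\Fbb[\pi,(X_i)]$ in the symbols $\pi$ of $\varpi$ and $X_i$ of $b_i$.
\end{lem}

\begin{proof}
Let $F^c$ be the closed $\Ocal$-span of all products of $\varpi$ and the $b_i$, in any order, of total weight at least $c$. This filtration is multiplicative. A commutator in $H$ is a product of elements $g_i^{p^2a}$ with $a\in\Z_p$, and $g_i^{p^2a}-1\in F^{p^2}$ by the binomial expansion. Hence $b_ib_j-b_jb_i\in F^{p^2}$, while $w_i+w_j<2p\leq p^2$. So reordering a product changes it by terms whose weight is larger by a fixed positive amount. By iteration, $F^c$ is the closed span of the ordered products of weight at least $c$. The lemma follows from the uniqueness of expansions in the $b^I$.
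\end{proof}

The filtration $v_W$ extends to $\Lambda[1/p]$ and, by continuity, to $D(H)$. For both rings the graded ring is $\Fbb[\pi^{\pm1},(X_i)]$.

\begin{lem}\label{stable}
Let $J\subset\Lambda^h$ be a submodule such that $\Lambda^h/J$ has no $p$-torsion, and let $\bar J$ be its image modulo $\varpi$. For all large $W$, the $v_W$-symbol of every element of $D(H)J$ lies in $(\gr\bar J)[\pi^{\pm1}]$.
\end{lem}

\begin{proof}
As $J[1/p]$ is dense in $D(H)J$, it suffices to treat $y\in J$. Choose $y_1,\dots,y_r\in J$ such that the symbols of the $\bar y_l$ generate $\gr\bar J$. Take $W$ so large that $v_W(\varpi)>v(\bar y_l)$ for all $l$. Then $y_l$ and $\bar y_l$ have the same symbol.

By successive approximation we have $\bar y=\sum\bar a_l\bar y_l$ with $v(\bar a_l)+v(\bar y_l)\geq v(\bar y)\geq v_W(y)$. Lift $\bar a_l$ to $a_l$ with $v_W(a_l)=v(\bar a_l)$. Then $y=\sum a_ly_l+\varpi y'$, and all terms have filtration at least $v_W(y)$. Moreover $y'\in J$, since $\Lambda^h/J$ has no $p$-torsion. We repeat this with $y'$. After finitely many steps the remainder is divisible by so large a power of $\varpi$ that it does not contribute to the symbol of $y$.
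\end{proof}

\subsection{A dimension bound in families}

\begin{theo}\label{bound}
Let $N$ be a finitely generated $A\dbl G_0\dbr$-module without $p$-torsion. Assume that for every $z\in Z(\gfrak)$ there is $a\in A[1/p]$ such that $z-a$ kills $N^\an$. Then $\dim N/\mfrak_AN\leq\nu$.
\end{theo}

\begin{proof}
Fix an embedding $\sigma$ and let $E^\sigma_{ab}$ be the standard basis of the corresponding factor of $\gfrak$. We first compute the symbols of these elements of $D(H)$.

Let $(\alpha^*)$ be the basis dual to $\mathcal B$ for the trace of $K_0/\Q_p$. Let $(\gamma_j)$ be the basis dual to $(\varpi_K^{\,j})$ for the trace of $K/K_0$. Euler's formula for $\gamma_j$, applied to the Eisenstein polynomial of $\varpi_K$, gives $\val(\gamma_j)=\val(\gamma_0)-j/e$. Writing $b_{j,\alpha,a,b}$ for the corresponding $b_i$, we have
\[E^\sigma_{ab}=p^{-2}\sum\nolimits_{j,\alpha}\sigma(\gamma_j\alpha^*)\log(1+b_{j,\alpha,a,b}).\]
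Among the terms of the logarithm whose exponent has valuation $l$, the one with exponent $p^l$ has the smallest filtration. Put $u=le+j$. The corresponding term of $E^\sigma_{ab}$ has filtration
\begin{equation}\label{convex}
p^{u/e}-Wu/e+CW,
\end{equation}
where $C$ depends only on $K$. For $u=le+j\geq 0$ define the matrix
\[Y_u=\sum\nolimits_\alpha\overline{\sigma(\alpha^*)}\,X_{j,\alpha}^{(p^l)},\qquad\text{where } X_{j,\alpha}=(X_{j,\alpha,a,b})_{a,b}.\]

Now fix a large $u$ and take $W=e(p^{(u+1)/e}-p^{u/e})$. The function \eqref{convex} is strictly convex, so it attains its minimum exactly at $u$ and $u+1$. Call this minimum $-\mu$. Then $\mu/W\to\infty$ as $u\to\infty$. All $E^\sigma_{ab}$ have filtration $-\mu$, and the matrix of their symbols is
\[\Xi=\epsilon\pi^rY_u+\epsilon'\pi^{r'}Y_{u+1}\qquad\text{with }\epsilon,\epsilon'\in\Fbb^\times,\ r\neq r'.\]

For $1\leq i\leq d$ choose $z_i\in Z(\gfrak)$ which equals $c_i((E^\sigma_{ab}))$ up to terms of lower degree in the $E^\sigma_{ab}$. Let $a_i\in A[1/p]$ be as in the hypothesis. The lower terms and $a_i$ have filtration at least $-(i-1)\mu-C'W$, with $C'$ independent of $u$. So for large $u$ the class of $z_i-a_i$ in degree $-i\mu$ is $c_i(\Xi)$.

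Write $N=\Lambda^h/J$. Then $(z_i-a_i)\Lambda^h\subset D(H)J$. By Lemma \ref{stable}, the coefficient of each power of $\pi$ in $c_i(\Xi)$ kills $\gr(N/\varpi N)$, and hence also its quotient $\gr(N/\mfrak_AN)$. Thus for all large $u$ the pair $(Y_u,Y_{u+1})$ is a nilpotent pencil at every point of the support of $\gr(N/\mfrak_AN)$.

Finally $Y_{u+n}=Y_u^{(p^f)}$. Moreover the map $(X_{j,\alpha})\mapsto(Y_{u+1},\dots,Y_{u+n})$ is injective on $\bar\Fbb_p$-points, because the $f$ Frobenius conjugates of the vector $(\overline{\sigma(\alpha^*)})_\alpha$ are linearly independent. By Proposition \ref{pencils} the support has dimension at most $\nu$. As $v$ is linearly equivalent to the $\mfrak$-adic filtration, the theorem follows.
\end{proof}

Since $N\mapsto N^\an$ is exact, the hypothesis of the theorem passes to submodules and to quotients without $p$-torsion.

\section{Application of patched modules}\label{patched}

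From now on we assume \eqref{hyp}.

\subsection{The patched module}
We recall what we need from \cite[\S\S2--4]{CEGGPS}; see also \cite[\S6]{EP}. The potentially diagonalizable lift of $\bar\rho$ required there exists by \cite[Theorem 1.2.2]{EG}. There are a complete local noetherian flat $\Ocal$-algebra $B$, a local homomorphism from $S=\Ocal\dbl\Z_p^r\dbr$ to $R_\infty=R\hat\otimes_\Ocal B$, and a non-zero $R_\infty\dbl\GL_d(\Ocal_K)\dbr$-module $M$ with the following properties.
\begin{enumerate}
\item[(M1)] The module $M$ is finitely generated and projective over $S\dbl\GL_d(\Ocal_K)\dbr$.
\item[(M2)] We have $\dim R_\infty=\dim S+nd(d+1)/2$.
\item[(M3)] Let $V$ be an irreducible algebraic representation of $\Res_{K/\Q_p}\GL_d$. Let $\tau$ be an inertial type and $\sigma(\tau)$ the smooth representation of $\GL_d(\Ocal_K)$ attached to it. Then $R$ acts on $(V\otimes\sigma(\tau))\otimes_{\Ocal\dbl\GL_d(\Ocal_K)\dbr}M$ through the reduced potentially crystalline deformation ring of type $\tau$ and of the regular weight attached to $V$.
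\end{enumerate}
In (M3), and below, representations are made into right modules by inversion. The module $M$ is finite free over $S\dbl G_0\dbr$. By (M2) we have
\begin{equation}\label{dimM}
\dim M=\dim S+nd^2=m+\dim B+\nu .
\end{equation}

A power of the maximal ideal of $R$ acts on $M$ by matrices with entries in the maximal ideal of $S\dbl G_0\dbr$. Hence the action of $R$ on $M^\an$ extends continuously to $\Ocal(\Xfrak)$, compare \cite[\S3.1]{BHS}.

The Harish-Chandra isomorphism, normalized by a sign and a shift, identifies $Z(\gfrak)$ with the ring of polynomial functions on $\Wcal$. The normalization is such that $z$ acts on the right module $V$ by its value at the weight attached to $V$. The subring $Z(\gfrak')$ consists of the functions that are unchanged when, for each $\sigma$, the roots of $P_\sigma$ are translated by a common constant. Pulling back by $\omega$ gives a homomorphism
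\[\zeta:Z(\gfrak)\longrightarrow\Ocal(\Xfrak).\]
Part (ii) of the next lemma and its proof come from \cite{DPS1}.

\begin{lem}\label{infchar}
{\rm (i)} Let $\tau$ be an inertial type. If $g\in\Ocal(\Xfrak)$ vanishes at all potentially crystalline points of type $\tau$ and regular weight, then $g$ kills $M^\an$.

{\rm (ii)} For $z\in Z(\gfrak)$ the operator $z-\zeta(z)$ kills $M^\an$.
\end{lem}

\begin{proof}
Fix $\tau$. Consider the representations $E=V\otimes\sigma(\tau)\otimes\eta$ of $\GL_d(\Ocal_K)\times\Z_p^r$, where $V$ is as in (M3) and $\eta$ is a continuous character of $\Z_p^r$.

A distribution that acts as zero on all $E$ is zero. Indeed, polynomials are dense in the locally analytic functions on $\GL_d(\Ocal_K)$, and a distribution on $\Z_p^r$ is determined by its values on characters \cite{Amice}. So the product of the distribution with any matrix coefficient of $\sigma(\tau)$ vanishes, and these coefficients have no common zero.

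By (M1) it therefore suffices to show that the operators in (i) and (ii) kill the finite dimensional spaces $E\otimes_{S\dbl\GL_d(\Ocal_K)\dbr}M$. This follows from (M3). On the reduced potentially crystalline space in question $g$ vanishes, and $\zeta(z)$ is the constant by which $z$ acts on $V$.
\end{proof}

\subsection{The fibers of the patched module}
For a prime $\pfrak$ of $R$ not containing $p$, let $M^\pfrak$ be the largest quotient of $M/\pfrak M$ that is torsion-free over $R/\pfrak$. We write $\pfrak_x$ for the prime defined by a point $x\in\Xfrak$.

\begin{prop}\label{fibers}
{\rm (i)} The module $M$ is torsion-free over $R$.

{\rm (ii)} For every $x\in\Xfrak$ we have $\dim M^{\pfrak_x}\geq\dim B+\nu$. In particular $(M/\pfrak_xM)[1/p]\neq0$.
\end{prop}

\begin{proof}
We restrict $M$ to a smaller polydisc, on which the weights are bounded. After enlarging $L$, write $R=\Ocal\dbl T_1,\dots,T_m\dbr$ with $x$ at the origin. Embed $R$ in $R'=\Ocal\dbl T'_1,\dots,T'_m\dbr$ by $T_i\mapsto\varpi T'_i$. The module $P=M\dbl T'_1,\dots,T'_m\dbr$ is finite free over $\Lambda'=S\dbl T'_1,\dots,T'_m\dbr\dbl G_0\dbr$. Put $t_i=T_i-\varpi T'_i$, and let $N$ be the quotient of $P/(t_1,\dots,t_m)P$ by its $p$-power torsion. It is finitely generated over $(R'\hat\otimes B)\dbl G_0\dbr$.

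\emph{Step 1. A given non-zero $y\in M$ has non-zero image in $N$ if $L$ is sufficiently ramified.}
Choose an open normal subgroup $H'$ of $G_0\times\Z_p^r$ such that $y$ is non-zero in the finite dimensional space of coinvariants $E=M_{H'}[1/p]$. The eigenvalues of the $T_i$ on $E$ have absolute value less than $1$. If $L$ is sufficiently ramified, they have absolute value less than $|\varpi|$. Letting $T'_i$ act as $T_i/\varpi$ then extends $M\to E$ to a map $N\to E$.

\emph{Step 2. Every non-zero submodule $Y\subset N$ has $\dim Y\geq\dim M$.}
We claim that $t_1,\dots,t_m$ is a regular sequence on $P[1/p]$. The operator $\partial_i=\partial/\partial T'_i$ acts on $P[1/p]/(t_1,\dots,t_{i-1})$, and $[\partial_i,t_i]=-\varpi$. So it preserves the $t_i$-power torsion of this module. By noetherianity the torsion is killed by some $t_i^c$. If $c\geq1$, it is then also killed by $[\partial_i,t_i^c]=-c\varpi t_i^{c-1}$. Hence it is zero, which proves the claim.

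The Koszul complex is therefore a free resolution of $N[1/p]$ of length $m$ over $\Lambda'[1/p]$. Suppose that $\dim Y<\dim M=\dim\Lambda'-m$. By (D1) we have $\Ext^i_{\Lambda'}(Y,\Lambda')=0$ for $i\leq m$. Shifting along the resolution gives $\Hom(Y,N[1/p])=0$, so $Y=0$.

\emph{Step 3. Every $(R'\hat\otimes B)\dbl G_0\dbr$-submodule $Y\subset N$ satisfies the hypothesis of Theorem \ref{bound}.}
Let $A$ be the power series ring on the variables of $S$, the $T'_i$ and a set of topological generators of $B$. It acts on $N$ through $R'\hat\otimes B$. The natural map $M^\an\to N^\an$ is continuous, commutes with $R$ and $Z(\gfrak)$, and its image generates $N^\an$. For $z\in Z(\gfrak)$ the series $\zeta(z)$ converges on the open unit polydisc, so $a=\zeta(z)(\varpi T')$ lies in $R'[1/p]$. By Lemma \ref{infchar} (ii) the central element $z-a$ kills $N^\an$, and hence $Y^\an$.

We now prove (i). Suppose that $\phi y=0$ with $\phi\in R$ and $y\in M$ both non-zero. By Step 1 we may assume that the kernel $Y$ of $\phi$ on $N$ is non-zero. The ring $R'\hat\otimes B$ is flat over $R'$, so $\phi$ is not a zero divisor in it. Step 3, Theorem \ref{bound} and (D3) give
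\[\dim Y\leq\dim\big((R'\hat\otimes B)/\phi\big)+\nu=m+\dim B-1+\nu .\]
By \eqref{dimM} this contradicts Step 2.

For (ii) we may assume that $N\neq0$, by Step 1. The module $N_0=N/(T'_1,\dots,T'_m)N$ is a quotient of $M/\pfrak_xM$. Step 2, (D3) and \eqref{dimM} give $\dim N_0\geq\dim B+\nu$. On the other hand $A$ acts on $N_0/\varpi N_0$ through $B/\varpi$. So Theorem \ref{bound}, applied to $N$, and (D3) give
\[\dim N_0/\varpi N_0\leq\dim B-1+\nu .\]
The $p$-power torsion of $N_0$ embeds in $N_0/\varpi^cN_0$ for large $c$, and hence satisfies the same bound. The quotient of $N_0$ by this torsion thus has dimension at least $\dim B+\nu$, and it is a quotient of $M^{\pfrak_x}$.
\end{proof}

\subsection{First consequences}

\begin{proof}[Proof of Theorem \ref{types}]
Let $g\in\Ocal(\Xfrak)$ vanish at the points in question. It kills $M^\an$ by Lemma \ref{infchar} (i). For $x\in\Xfrak$ the module $M^\an/\pfrak_xM^\an$ is non-zero, by Proposition \ref{fibers} (ii) and faithful flatness. As $g$ acts on it by $g(x)$, we get $g(x)=0$.
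\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Let $\pfrak$ be a prime of $R$ not containing $p$, and let $D$ be the dimension of $(R/\pfrak)[1/p]$. We show by induction on $D$ that
\begin{equation}\label{lower}
\dim M^\pfrak\geq D+\dim B+\nu .
\end{equation}
For $D=0$ this is Proposition \ref{fibers} (ii). Let $D\geq1$. The $R/\pfrak$-torsion of $M/\pfrak M$ is killed by some $\phi\notin\pfrak$. Choose a prime $\qfrak\supset\pfrak$ of height one over $\pfrak$ with $p\phi\notin\qfrak$, and an element $t\in\qfrak\setminus\pfrak$. Then $M^\qfrak$ is a quotient of $M^\pfrak/tM^\pfrak$. So (D2) and the induction hypothesis give \eqref{lower}.

Now suppose that $\omega$ is constant on the closed points of $\Spec(R/\pfrak)[1/p]$. After enlarging $L$ we may assume that its value is $L$-rational. The subspace of $\Xfrak$ defined by $\pfrak$ is reduced, so each $\zeta(z)$ is congruent to a constant modulo $\pfrak\Ocal(\Xfrak)$. By Lemma \ref{infchar} (ii), Theorem \ref{bound} applies to $M^\pfrak$ with $A=S$. Hence $\dim M^\pfrak\leq\dim S+\nu$. By \eqref{dimM} we have $\dim S=d^2+\dim B+\nu$. Comparing with \eqref{lower} gives $D\leq d^2+\nu$.
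\end{proof}

\section{The main theorem}

Fix a character $\chi:Z(\gfrak')\to L$. Let $\mathfrak L=\prod_\sigma M_d(\Ocal)\oplus\Ocal^r$, a Lie lattice in $\gfrak\oplus L^r$. For $a\geq1$ let $U_a^\circ$ be the $p$-adic completion of the enveloping algebra of $p^a\mathfrak L$. We put
\[U_a=U_a^\circ[1/p],\qquad U_{a,\chi}=U_a/(\ker\chi)U_a,\qquad H_a=(1+p^{a+1}M_d(\Ocal_K))\times p^{a+1}\Z_p^r .\]
The exponential series maps $H_a$ into $1+pU_a^\circ$. This map extends to a continuous homomorphism $D(H_a)\to U_a$, which is the identity on the Lie algebra.

\subsection{A density result for eigenfunctions}
The following statement is a variant of the main result of \cite{AW}. We give a direct proof.

\begin{prop}\label{domain}
For all large $a$ the ring $U_{a,\chi}$ is a domain, and the map $\Ocal\dbl H_a\dbr\to U_{a,\chi}$ is injective.
\end{prop}

\begin{proof}
The ideal $\ker\chi$ is generated by elements $z_{i,\sigma}$, for $2\leq i\leq d$, whose leading term is $c_i$ on the factor $\sigma$ of $\gfrak'$. For large $a$ the elements $p^{ai}z_{i,\sigma}$ lie in $U_a^\circ$, and they reduce to these $c_i$ in the polynomial ring $U_a^\circ/\varpi$. As $p\nmid d$, the reductions form a regular sequence and generate a prime ideal. Indeed they define the product of an affine space with $n$ copies of the nilpotent cone of $\mathfrak{sl}_d$, and this cone is a geometrically integral complete intersection \cite[\S7]{Jantzen}. So the quotient of $U_a^\circ$ by the $p^{ai}z_{i,\sigma}$ is flat over $\Ocal$ and $\varpi$-adically separated, and its reduction is a domain. Hence $U_{a,\chi}$ is a domain.

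For the second claim let $\mathbb H$ be the affinoid group over $\C_p$ whose group of points is
\[\prod\nolimits_\sigma\big(1+p^aM_d(\Ocal_{\C_p})\big)\times p^a\Ocal_{\C_p}^r .\]
It is the product of its subgroup $\mathbb H'$, on which the determinants are $1$ and the last component is $0$, with a central subgroup. The algebra $U_a$ acts continuously on the analytic functions on $\mathbb H$ by left invariant operators. For such a function $\Phi$ and $\theta\in\Ocal\dbl H_a\dbr$, Taylor's formula gives
\begin{equation}\label{taylor}
(\theta\Phi)(1)=\int_{H_a}\Phi\,d\theta .
\end{equation}

Choose a vector $(x_1,\dots,x_d)$ over $\C_p$ whose entries are algebraically independent over $\Q_p$. A matrix $\gamma$ over $\bar\Q_p$ that preserves the line through it is scalar, because $(\gamma x)_ix_j=(\gamma x)_jx_i$ must then hold as an identity of polynomials. Choose $g_0\in\prod_\sigma\SL_d(\Ocal_{\C_p})$ such that the first column of each component spans this line.

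For $h\in\mathbb H$ with component $h'\in\mathbb H'$ write $g_0^{-1}h'g_0=\bar u\,t\,u$, where $\bar u$ is lower unipotent, $t$ is diagonal and $u$ is upper unipotent. Let $\mathcal A$ be the $\C_p$-algebra of functions generated by the entries of $\bar u$ and the coordinates of the central component of $h$. It separates the points of $H_a$. Indeed, if $h_1,h_2\in H_a$ have the same $\bar u$ and the same central component, then $h_1^{-1}h_2$ lies in $\mathbb H'$ and preserves the chosen line. So it is scalar, and hence trivial.

Let $\kappa$ be a weight of the diagonal Cartan subalgebra of $\gfrak'$, with values in $\bar L$, such that $Z(\gfrak')$ acts by $\chi$ on highest weight vectors of weight $\kappa$. For large $a$ the function $\Phi_0(h)=\exp\kappa(\log t)$ is analytic on $\mathbb H$ and has no zeros. Every function in $\Phi_0\mathcal A$ is a highest weight vector of weight $\kappa$ for the Borel subalgebra obtained by conjugating by $g_0$. It is therefore killed by $\ker\chi$.

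If $\theta$ maps to zero in $U_{a,\chi}$, then by \eqref{taylor} the measure $\theta$ vanishes on $\Phi_0\mathcal A$. By Kaplansky's version of the Stone--Weierstrass theorem \cite{Kaplansky}, this space is dense in the continuous functions $H_a\to\C_p$. Hence $\theta=0$.
\end{proof}

\subsection{End of the proof}
Let $\mathfrak Y\subset\Xfrak$ be the closed subspace defined by $\zeta(\ker\chi)$.

\begin{theo}\label{projective}
The space $\mathfrak Y$ is not empty. No non-zero element of $R$ vanishes on a non-empty open subset of $\mathfrak Y$.
\end{theo}

\begin{proof}
Take $a$ as in Proposition \ref{domain} and put
\[M_a=U_a\otimes_{\Ocal\dbl H_a\dbr}M=U_a\otimes_{D(H_a)}M^\an,\qquad M_{a,\chi}=M_a/(\ker\chi)M_a .\]
The module $M_{a,\chi}$ is free of positive rank over $U_{a,\chi}$. The ring $\Ocal(\Xfrak)$ acts on it, and $\zeta(\ker\chi)$ acts as zero by Lemma \ref{infchar} (ii). So $\zeta(\ker\chi)$ does not generate the unit ideal, and $\mathfrak Y\neq\emptyset$.

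Let $\phi\in R$ be non-zero. We claim that it acts injectively on $M_{a,\chi}$. Identify $M$ with a module of row vectors over $\Ocal\dbl H_a\dbr$, so that $\phi$ is right multiplication by a square matrix $F$. By Proposition \ref{fibers} (i) this matrix is invertible over the skew field of fractions of the noetherian domain $\Ocal\dbl H_a\dbr$. Clearing denominators gives $FF'=\theta\cdot1$ with $\theta\neq0$. By Proposition \ref{domain} the element $\theta$ is not a zero divisor in $U_{a,\chi}$, and the claim follows.

Suppose that $\phi$ vanishes at all points of a neighborhood of $x$ in $\mathfrak Y$. We may assume that $x$ is $L$-rational. Then some power $\phi^c$ is zero in $\Ocal_{\mathfrak Y,x}$. The annihilator of $\phi^c\in\Ocal_{\mathfrak Y}$ is a coherent ideal of $\Ocal_\Xfrak$ whose stalk at $x$ is the unit ideal. So there is $g\in\Ocal(\Xfrak)$ with
\[g(x)\neq0\qquad\text{and}\qquad \phi^cg\in\zeta(\ker\chi)\,\Ocal(\Xfrak).\]
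Thus $\phi^cg$ kills $M_{a,\chi}$. By the claim, $g$ kills $M_{a,\chi}$ for all large $a$.

Put $M_x=M/\pfrak_xM$. The module $U_a\otimes_{\Ocal\dbl H_a\dbr}M_x$ is a quotient of $M_{a,\chi}$ by Lemma \ref{infchar} (ii), and $g$ acts on it by the non-zero scalar $g(x)$. To reach a contradiction it remains to see that this module is non-zero for large $a$.

By Proposition \ref{fibers} (ii), the continuous dual $\Hom(M_x,L)$ is a non-zero admissible Banach representation of $G_0\times\Z_p^r$. Its locally analytic vectors are dense by \cite[Theorem 7.1]{ST}. So for some $a_0$ the Banach space $\Pi$ of vectors that are rigid analytic on $H_{a_0}$ is non-zero. The Lie algebra acts on $\Pi$ by bounded operators. For large $a$ this action extends to $U_a$, compatibly with the action of $H_a$. The dual of $\Pi$ is then a $U_a$-module that receives a non-zero $\Ocal\dbl H_a\dbr$-linear map from $M_x$. Hence $U_a\otimes_{\Ocal\dbl H_a\dbr}M_x\neq0$.
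\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As $p\nmid d$, the rule $\rho\mapsto\rho\otimes(\psi\cdot\det\rho^{-1})^{1/d}$ defines a retraction $\Xfrak\to\Xfrak^\psi$. It comes from an injective homomorphism $R^\psi\to R$.

Let $w\in\Wcal^\psi$, which we may assume to be $L$-rational, and let $\chi$ be evaluation at $w$ on $Z(\gfrak')$. The points of $\mathfrak Y$ are the lifts whose weights at each $\sigma$ differ from those of $w$ by a common translation. So $\mathfrak Y$ is, as a set, the preimage of $\omega^{-1}(w)\cap\Xfrak^\psi$ under the retraction. By Theorem \ref{projective} this fiber is not empty.

Suppose that $\phi\in R^\psi$ vanishes on an irreducible component of the fiber. Then it vanishes on a non-empty open subset of the fiber, namely the complement of the other components. Its image in $R$ thus vanishes on a non-empty open subset of $\mathfrak Y$, and Theorem \ref{projective} gives $\phi=0$.
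\end{proof}

\end{document}
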